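\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\hypersetup{hidelinks}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{Remark*}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Sine}{\mathrm{Sine}}
\newcommand{\Airy}{\mathrm{Airy}}

\title{Negative Association of Level Spacings in Beta Ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $\beta>0$, the nearest-neighbour spacings of the
circular $\beta$-ensemble are negatively associated, and that increasing the
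prescribed values of some spacings makes the remaining ones stochastically
smaller. Negative association also holds for the Gaussian ensemble, for the
Laguerre and Jacobi ensembles with nonnegative exponents, and for the
$\Sine_\beta$ and $\Airy_\beta$ processes. In particular, the spacing
autocovariance of $\Sine_\beta$ is strictly negative at every nonzero lag, and
the variance of the $k$th ordered level is strictly concave in $k$. As
applications, we obtain summable correlations for Lipschitz functions of the
spacings and Hoeffding bounds that hold uniformly in $\beta$.
\end{abstract}

\section{Introduction}

The circular $\beta$-ensemble (C$\beta$E) consists of $N\ge2$ points
$e^{i\theta_1},\ldots,e^{i\theta_N}$ whose angles have joint density
proportional to
\begin{equation}\label{eq:cbe}
 \prod_{1\le j<k\le N}|e^{i\theta_j}-e^{i\theta_k}|^\beta,\qquad\beta>0.
\end{equation}
We choose one point uniformly at random and denote by $G_1,\ldots,G_N$ the
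lengths of the successive arcs between neighbouring points, starting from it.
When the angles are rescaled to unit density, they converge to the stationary
$\Sine_\beta$ process \cite{KS09,VV09,VV17}. Under the Palm measure of this
process, the successive spacings form a stationary sequence
$(s_k)_{k\in\mathbb Z}$ of mean one. We write
\[
 C_\beta(k):=\Cov(s_0,s_k).
\]

These autocovariances are a classical measure of spectral rigidity
\cite{Brody81}. Dyson's conjecture for their decay reads
$C_\beta(k)\sim-1/(\beta\pi^2k^2)$ as $k\to\infty$; see \cite{RTK23}. At fixed
lags, Bohigas, Leboeuf and S\'anchez \cite{BLS01} gave approximate formulas,
and Le Ca\"er, Male and Delannay \cite{LMD07} studied the correlations
numerically for general $\beta$. For $\beta=2$, Riser, Tian and Kanzieper
\cite{RTK23} obtained a Painlev\'e V representation and a large-$k$ expansion,
which gives the negative sign at sufficiently large lags. The same authors
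\cite{TRK26} derived a sum rule for $C_2$ and the asymptotics of the variance
of the $k$th ordered level. Approximations and numerical values point to a
negative sign at every lag. To our knowledge, this has not been proved for any
$\beta$.

More is known about the dependence between positions and between counts.
Baslingker, Krishnapur and Madiman \cite{BKM24} showed that the ordered points
of a one-dimensional log-gas are positively associated. With one point held
fixed, this kind of inequality gives a sign for two adjacent gaps, but not for
gaps further apart. Log-concavity of the gaps is studied in \cite{BKM24} and by
Johnston \cite{Johnston26}. For determinantal measures, the counts in disjoint
sets are negatively associated \cite{Lyons03,BBL09}, and Nikeghbali
\cite{Nik26} proved for all $\beta$ that the number of $\Sine_\beta$ points in
an interval is distributed as a sum of independent Bernoulli variables. These
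statements about counts do not address the joint law of spacings with
prescribed labels.

This leads to the question of whether any two gaps of a $\beta$-ensemble are
negatively correlated and, more generally, whether the same is true of
increasing functions of disjoint sets of gaps. We answer both questions
affirmatively for the classical ensembles and their bulk and soft-edge limits,
at every $\beta>0$.

\subsection{Main results}

Following Joag-Dev and Proschan \cite{JP83}, we call a family $(X_i)$
\emph{negatively associated} if
\begin{equation}\label{eq:NA}
 \Cov\bigl(f(X_I),h(X_J)\bigr)\le0
\end{equation}
for all disjoint finite sets $I,J$ and all bounded continuous increasing
functions $f,h$. By approximation, \eqref{eq:NA} extends to all increasing
functions for which $f(X_I)$ and $h(X_J)$ are square integrable. The property
passes to subfamilies and to weak limits.

\subsubsection*{Finite ensembles}

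\begin{Theorem}\label{thm:circle}
Let $\beta>0$ and $N\ge2$. The spacings of the ensemble \eqref{eq:cbe} have
the following properties.
\begin{enumerate}
\item[(i)] Let $I$ be a proper subset of $\{1,\ldots,N\}$ and let $h$ be
continuous and increasing. Then $\E[h(G_{I^c})\mid G_I=x]$ is a decreasing
function of $x$ on $\{x_i>0,\ \sum_{i\in I}x_i<2\pi\}$.
\item[(ii)] The vector $(G_1,\ldots,G_N)$ is negatively associated, and it
remains so under each conditioning in {\rm(i)}.
\item[(iii)] $\Cov(G_i,G_j)<0$ whenever $i\ne j$.
\end{enumerate}
\end{Theorem}

Property (i) is known as \emph{negative regression}. In general it does not
imply negative association; see Su and Hu \cite{SH26}.

On the real line, let $\lambda_1<\cdots<\lambda_N$ have density proportional to
\begin{equation}\label{eq:line}
 \prod_{i<j}(\lambda_j-\lambda_i)^\beta\prod_{i=1}^N v(\lambda_i).
\end{equation}

\begin{Theorem}\label{thm:line}
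Let $\beta>0$ and $\alpha,\gamma\ge0$. Each of the following vectors is
negatively associated:
\begin{enumerate}
\item[(i)] $(\lambda_2-\lambda_1,\ldots,\lambda_N-\lambda_{N-1})$, for
$v(x)=e^{-x^2/2}$ on $\R$;
\item[(ii)] $(\lambda_1,\lambda_2-\lambda_1,\ldots,\lambda_N-\lambda_{N-1})$,
for $v(x)=x^\alpha e^{-x}$ on $(0,\infty)$;
\item[(iii)]
$(\lambda_1,\lambda_2-\lambda_1,\ldots,\lambda_N-\lambda_{N-1},1-\lambda_N)$,
for $v(x)=x^\alpha(1-x)^\gamma$ on $(0,1)$.
\end{enumerate}
\end{Theorem}

\begin{Remark*}
The condition $\alpha\ge0$ cannot be dropped from (ii). For $N=2$, the pair
$(x,g)=(\lambda_1,\lambda_2-\lambda_1)$ has density proportional to
$x^\alpha(x+g)^\alpha g^\beta e^{-2x-g}$. If $-1<\alpha<0$, its logarithm has a
positive mixed derivative, and the covariance is positive.
\end{Remark*}

\begin{Corollary}\label{cor:hoeffding}
Let $F(t):=\Prob(G_1\le t)$ and $\widehat F(t):=N^{-1}\#\{i:G_i\le t\}$. For
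all $\beta>0$, $N\ge2$ and $t,x>0$,
\begin{gather*}
 \Prob\bigl(|\widehat F(t)-F(t)|\ge x\bigr)\le2e^{-2Nx^2},\\
 \Prob(\max_iG_i\le t)\le F(t)^N,\qquad
 \Prob(\min_iG_i>t)\le(1-F(t))^N.
\end{gather*}
\end{Corollary}

\begin{proof}
The $G_i$ are identically distributed. Repeated use of \eqref{eq:NA} gives
$\E\prod_i\phi(G_i)\le(\E\phi(G_1))^N$ for bounded monotone $\phi\ge0$.
Indicator functions give the last two bounds. The choice
$\phi(g)=\exp(\theta\mathbf1_{\{g\le t\}})$, $\theta\in\R$, and Hoeffding's
lemma give the first.
\end{proof}

\subsubsection*{Bulk and edge limits}

Let $\zeta_1>\zeta_2>\cdots$ be the points of the $\Airy_\beta$ process
\cite{RRV11}, and set $\Delta_k:=\zeta_k-\zeta_{k+1}$.

\begin{Theorem}\label{thm:limits}
For every $\beta>0$, the sequences $(s_k)_{k\in\mathbb Z}$ and
$(\Delta_k)_{k\ge1}$ are negatively associated. Moreover,
\begin{equation}\label{eq:sine-strict}
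 C_\beta(k)<0\qquad\text{for all }k\ge1\text{ and }\beta>0,
\end{equation}
and, for $\beta=2$,
\begin{equation}\label{eq:airy-strict}
 \Cov(\Delta_i,\Delta_j)<0\qquad\text{for all }i\ne j.
\end{equation}
\end{Theorem}

Let $V_\beta(k):=\Var(s_1+\cdots+s_k)$ be the variance of the $k$th level seen
from a typical point, with $V_\beta(0)=0$.

\begin{Corollary}\label{cor:variance}
For every $\beta>0$, the sequence $V_\beta$ is strictly increasing and strictly
concave, and $\sum_{k\ge1}|C_\beta(k)|\le C_\beta(0)/2$. If $I,J$ are disjoint
finite sets and $f,h$ are $1$-Lipschitz for the $\ell^1$ norm, then
\begin{equation}\label{eq:lipschitz}
 |\Cov(f(s_I),h(s_J))|\le\sum_{i\in I}\sum_{j\in J}|C_\beta(i-j)|.
\end{equation}
\end{Corollary}

\begin{proof}
Stationarity gives
\[
 V_\beta(k+1)-V_\beta(k)=C_\beta(0)+2\sum_{j=1}^kC_\beta(j).
\]
These increments decrease strictly by \eqref{eq:sine-strict}. Since
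$V_\beta\ge0$, they are all positive, which proves the first assertions.

For \eqref{eq:lipschitz}, we use a standard argument; compare \cite{Newman84}.
Put $S_I:=\sum_{i\in I}s_i$. The functions $S_I\pm f$ and $S_J\pm h$ are
increasing. Adding $\Cov(S_I+f,S_J+h)\le0$ and $\Cov(S_I-f,S_J-h)\le0$ gives
$\Cov(f,h)\le-\Cov(S_I,S_J)$. The same bound holds with $-f$ in place of $f$.
\end{proof}

\subsection{Interpretation of the results}

In the gap variables, the logarithm of the density \eqref{eq:cbe} has negative
mixed derivatives, so any two gaps compete directly. There is also an indirect
effect of the opposite sign: a large gap compresses its neighbour, which leaves
more room for the next gap. The indirect effect can prevail. For example, the
density proportional to
\[
 (g_1+g_2)(g_2+g_3)e^{-g_1-g_2-g_3}\qquad\text{on }(0,\infty)^3
\]
is log-concave and contains two of the factors of a Vandermonde product, yet
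$\Cov(g_1,g_3)=1/25$. The theorems state that, once all pairs interact, the
direct effect is never outweighed.

Our results concern signs and hold at every finite distance. They do not give
the decay rate of $C_\beta$, and we do not treat \eqref{eq:line} with a general
weight.

\subsection{Proof strategy}

Conditioning on one gap of the circular ensemble confines the other particles
to the complementary arc, between two charged walls. We show that all their
gaps increase stochastically when the walls move apart. On the line, Dyson
Brownian motion preserves the ordering of gaps; see \cite[Section~4.3]{AGZ10}
and, for line ensembles, Aggarwal and Huang \cite{AH23}. That comparison uses
the decrease of the repulsion's derivative with the distance in the linear
order. It does not carry over to the circle, where particles also interact
across the conditioned gap.

Instead, we construct a velocity field which transports the conditional law as
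the walls move and in which the velocities are ordered like the particles. As
in the Helffer--Sj\"ostrand approach to gap statistics \cite{EY15}, the field
is the gradient of the solution to a Poisson equation. We take the gradient in
the stereographic coordinates $w_i=\tan y_i$, with the pole placed inside the
conditioned gap. The resulting operator is of Hua--Pickrell type
\cite{Assiotis20}. Its noise is affine in $w$, and such noise preserves
convexity; see \cite{JT04}. The additional fact we need is that the force
across each gap is also convex in $w$. It allows us to find a solution that is
symmetric and convex, and the gradient of such a function is automatically
ordered.

The monotonicity in one gap persists when each gap is given a Gamma weight. To
deduce negative association, we adapt the argument of Feder and Mihail
\cite{FM92} from binary to continuous variables. Conditioning on a coordinate
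is replaced by a short Poisson observation of it, in the spirit of localization
schemes \cite{CE22}, and induction is replaced by an extremal argument. Strong
weights then merge particles into arbitrary positive charges, and the ensembles
on the line arise as limits. Finally, large-gap asymptotics rule out a
vanishing covariance in \eqref{eq:sine-strict} and \eqref{eq:airy-strict}.

\subsection{Organization of the paper}

Section~\ref{sec:mono} contains the construction of the velocity field and the
monotonicity in one gap. In Section~\ref{sec:NA}, we pass to negative
association and prove Theorems~\ref{thm:circle} and~\ref{thm:line}. The bulk
and edge limits are treated in Section~\ref{sec:limits}.

\subsection*{Notation}

\begin{itemize}
\item Increasing and decreasing are meant coordinatewise and in the weak sense.
For a vector $x$, we write $x_I=(x_i)_{i\in I}$ and denote its increasing
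rearrangement by $x^\uparrow$. We call $x$ ordered if $x=x^\uparrow$.
\item It is convenient to use a circle of length $\pi$. Set
$\Sigma_N:=\{g\in[0,\pi]^N:\sum_kg_k=\pi\}$. For $q\in(0,\infty)^N$,
$a\in[0,\infty)^N$ and $c\in\R^N$, let $\mu_{q,a,c}$ be the probability measure
on $\Sigma_N$ with density proportional to
\begin{equation}\label{eq:model}
 \prod_{1\le i<j\le N}\sin^{q_iq_j}(g_i+\cdots+g_{j-1})
 \prod_{k=1}^Ng_k^{a_k}e^{-c_kg_k}.
\end{equation}
Here $q_i$ is the charge of particle $i$, and $g_i$ is the gap following it.
Since $\sin(\pi-x)=\sin x$, this family is invariant under cyclic relabelling.
\item We write $\mu_{a,c}$ when all charges equal $\sqrt\beta$. Thus
$(G_1,\ldots,G_N)/2$ has law $\mu_{0,0}$.
\item Conditional laws always refer to the continuous versions obtained by
restricting the density and normalizing.
\end{itemize}

\section{Monotonicity in One Gap}\label{sec:mono}

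This section is devoted to the following statement.

\begin{Proposition}\label{prop:mono}
Fix $e\in\{1,\ldots,N\}$, and let $h$ be a continuous increasing function of
$(g_k)_{k\ne e}$. Under $\mu_{a,c}$, the function $s\mapsto\E[h\mid g_e=s]$ is
decreasing on $(0,\pi)$.
\end{Proposition}

We may take $e=N$ and $n:=N-2\ge1$, the case $N=2$ being trivial. Write
$s=\pi-2\ell$, with $0<\ell<\pi/2$, and place the particles at
\[
 -\ell=y_0<y_1<\cdots<y_n<y_{n+1}=\ell.
\]
Let $\Omega_\ell$ be the set of such $(y_1,\ldots,y_n)$. In this section the
remaining gaps are renumbered, together with their parameters, as
$g_k=y_{k+1}-y_k$, $0\le k\le n$. The conditional density on $\Omega_\ell$ is
proportional to
\[
 \rho:=\prod_{0\le i<j\le n+1}\sin^\beta(y_j-y_i)
 \prod_{k=0}^ng_k^{a_k}e^{-c_kg_k}.
\]
Viewing $\rho$ as a function of $g_0,\ldots,g_n$, we define the force across
the $k$th gap by
\begin{equation}\label{eq:force}
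 B_k:=\frac{\partial\log\rho}{\partial g_k}
 =\beta\sum_{i\le k<j}\cot(y_j-y_i)+\frac{a_k}{g_k}-c_k.
\end{equation}

\subsection{Stereographic coordinates}

Fix $\ell$ and set $w_i:=\tan y_i$ for $0\le i\le n+1$. Then $\Omega_\ell$
becomes the bounded convex domain
\[
 W:=\{w\in\R^n:-\tan\ell<w_1<\cdots<w_n<\tan\ell\}.
\]
We write $\partial_i=\partial/\partial w_i$ for $1\le i\le n$ and adopt the
convention $\partial_0=\partial_{n+1}=0$.

\begin{Lemma}\label{lem:force}
Each $B_k$ is a smooth convex function on $W$, and
\begin{equation}\label{eq:cooperative}
 (\partial_{l+1}-\partial_l)B_k\ge0,\qquad0\le l\le n,\quad l\ne k.
\end{equation}
\end{Lemma}

\begin{proof}
We have $\cot(y_j-y_i)=\Gamma(w_i,w_j)$, where, for $x<z$,
\[
 \Gamma(x,z):=\frac{1+xz}{z-x}=\frac{1+(x+z)^2/4}{z-x}-\frac{z-x}4.
\]
The function $\Gamma$ is convex, because $(m,d)\mapsto(1+m^2)/d$ is convex for
$d>0$. Next, define $\Theta:\R\to\R$ by $\Theta(\cot g)=1/g$ for $0<g<\pi$. Its
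derivative $\Theta'(\cot g)=(\sin g/g)^2$ is positive and decreasing in $g$, so
$\Theta$ is increasing and convex. Therefore
$1/g_k=\Theta(\Gamma(w_k,w_{k+1}))$ is convex, and so is $B_k$.

Differentiation gives
\[
 \partial_x\Gamma=\frac{1+z^2}{(z-x)^2},\qquad
 \partial_z\Gamma=-\frac{1+x^2}{(z-x)^2}.
\]
The sum in \eqref{eq:force} thus has $w_i$-derivative
$\beta\sum_{j>k}(1+w_j^2)/(w_j-w_i)^2$ for $1\le i\le k$, which is positive and
increases with $i$. For $k<j\le n$, its $w_j$-derivative is
$-\beta\sum_{i\le k}(1+w_i^2)/(w_j-w_i)^2$, which is negative and increases
with $j$. The term $a_k/g_k$ adds a nonnegative quantity to $\partial_kB_k$ and
a nonpositive one to $\partial_{k+1}B_k$. Hence
\[
 0\le\partial_1B_k\le\cdots\le\partial_kB_k,\qquad
 \partial_{k+1}B_k\le\cdots\le\partial_nB_k\le0,
\]
which is \eqref{eq:cooperative}.
\end{proof}

Define $b_i:=B_{i-1}-B_i$ for $1\le i\le n$, and
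\[
 L:=\sum_{i=1}^n(1+w_i^2)\partial_i^2+\sum_{i=1}^nb_i\partial_i,\qquad
 \mathcal U:=\{u\in\R^n:-1\le u_1\le\cdots\le u_n\le1\}.
\]
For $u\in\R^n$, we always set $u_0:=-1$ and $u_{n+1}:=1$. Summation by parts
gives
\begin{equation}\label{eq:parts}
 \sum_{k=0}^n(u_{k+1}-u_k)B_k=u\cdot b+B_0+B_n.
\end{equation}

\subsection{A convex solution of the Poisson equation}

Let $\mathcal K$ be the convex set of all functions $\psi:\R^n\to\R$ that are
convex, symmetric under permutations, and $1$-Lipschitz for the $\ell^1$ norm.
We denote the Legendre transform by $\psi^*$.

\begin{Lemma}\label{lem:class}
\leavevmode
\begin{enumerate}
\item[(i)] If $\psi\in\mathcal K$ and $w$ is ordered, then $\psi$ has a
subgradient at $w$ that belongs to $\mathcal U$. Equivalently,
$\psi(w)=\max_{u\in\mathcal U}\{u\cdot w-\psi^*(u)\}$.
\item[(ii)] If $H:\R^n\to\R$ is a supremum of affine functions with slopes in
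$\mathcal U$, then $w\mapsto H(w^\uparrow)$ belongs to $\mathcal K$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Any subgradient $u$ at $w$ lies in $[-1,1]^n$. By symmetry,
$\psi^*(u^\uparrow)=\psi^*(u)$, and the rearrangement inequality gives
$u^\uparrow\cdot w\ge u\cdot w$. Hence $u^\uparrow$ is also a subgradient,
proving (i). For $u\in\mathcal U$, the same inequality shows that
$u\cdot w^\uparrow$ is the maximum of $u\cdot\sigma w$ over all permutations
$\sigma$. This function belongs to $\mathcal K$, and (ii) follows by taking a
supremum.
\end{proof}

We approximate the evolution generated by $L$ by a noise step followed by a
drift step. Let $\xi_i,\eta_i$, $1\le i\le n$, be independent uniform signs,
and define the random maps
\begin{equation}\label{eq:random-map}
 F_\tau(w)_i:=\bigl(w_i+\tau^2b_i(w)\bigr)(1+\sqrt2\,\tau\xi_i)
 +\sqrt2\,\tau\eta_i,\qquad w\in W.
\end{equation}

\begin{Lemma}\label{lem:step}
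Let $K\subset W$ be compact and nonempty. For all sufficiently small $\tau>0$,
there is a map $\mathsf T:\mathcal K\to\mathcal K$ such that
\begin{equation}\label{eq:step}
 \mathsf T\psi(w)=\E\,\psi(F_\tau(w))+\tau^2(B_0+B_n)(w),\qquad w\in K.
\end{equation}
\end{Lemma}

\begin{proof}
Set $\Lambda:=\max_{i,k}\max_K|\partial_iB_k|$. We take $\tau$ so small that
$2\tau^2\le1$, that $2\tau^2\Lambda\le1$, and that $w+\tau^2b(w)$ is ordered
for every $w\in K$.

For $\psi\in\mathcal K$, let
\[
 \phi(w):=\E\,\psi\Bigl(\bigl(w_i(1+\sqrt2\,\tau\xi_i)
 +\sqrt2\,\tau\eta_i\bigr)_{i=1}^n\Bigr),\qquad w\in\R^n.
\]
The function $\phi$ is convex because the argument of $\psi$ is affine in $w$.
It is symmetric because the pairs $(\xi_i,\eta_i)$ are exchangeable. It is
$1$-Lipschitz because $\E|1+\sqrt2\,\tau\xi_i|=1$. Thus $\phi\in\mathcal K$.

For the drift step, define on $\R^n$
\[
 H(w):=\sup\Bigl\{u\cdot w-\phi^*(u)+\tau^2\sum_{k=0}^n(u_{k+1}-u_k)
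 \bigl[B_k(z^k)+\nabla B_k(z^k)\cdot(w-z^k)\bigr]\Bigr\},
\]
where the supremum is over $u\in\mathcal U$ with $\phi^*(u)<\infty$ and over
$z^0,\ldots,z^n\in K$. It is finite, since $u\cdot w-\phi^*(u)\le\phi(w)$ and
$K$ is compact. The affine function inside the braces has slope
\[
 u'=u+\tau^2\sum_{k=0}^n(u_{k+1}-u_k)\nabla B_k(z^k).
\]
For $0\le l\le n$, our conventions at $0$ and $n+1$ and the inequality
\eqref{eq:cooperative} give
\begin{align*}
 u'_{l+1}-u'_l
 &=u_{l+1}-u_l+\tau^2\sum_{k=0}^n(u_{k+1}-u_k)
   (\partial_{l+1}-\partial_l)B_k(z^k)\\
 &\ge(u_{l+1}-u_l)(1-2\tau^2\Lambda)\ge0.
\end{align*}
Hence $u'\in\mathcal U$, and $\mathsf T\psi(w):=H(w^\uparrow)$ belongs to
$\mathcal K$ by Lemma~\ref{lem:class}(ii).

Now let $w\in K$. Since $B_k$ is convex and $u_{k+1}\ge u_k$, the choice
$z^k=w$ is optimal. By \eqref{eq:parts},
\[
 \mathsf T\psi(w)=\sup_{u\in\mathcal U}
 \bigl\{u\cdot(w+\tau^2b(w))-\phi^*(u)\bigr\}+\tau^2(B_0+B_n)(w).
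\]
By Lemma~\ref{lem:class}(i), the supremum equals $\phi(w+\tau^2b(w))$. This
proves \eqref{eq:step}.
\end{proof}

\begin{Lemma}\label{lem:poisson}
There exist $\psi\in\mathcal K$, smooth on $W$, and $\kappa\in\R$ such that
\begin{equation}\label{eq:poisson}
 L\psi+B_0+B_n=\kappa\qquad\text{on }W.
\end{equation}
\end{Lemma}

\begin{proof}
Take $K$, $\tau$ and $\mathsf T$ as in Lemma~\ref{lem:step}, and an integer
$M\ge\tau^{-4}$. Set $\psi^{(0)}:=0$, $\psi^{(r+1)}:=\mathsf T\psi^{(r)}$ and
$\bar\psi:=M^{-1}\sum_{r=0}^{M-1}\psi^{(r)}\in\mathcal K$. The right-hand side
of \eqref{eq:step} is affine in $\psi$. Averaging over $r$ therefore gives, for
$w\in K$,
\[
 \E\,\bar\psi(F_\tau(w))-\bar\psi(w)+\tau^2(B_0+B_n)(w)=\frac{\psi^{(M)}(w)}M.
\]
Here $|\psi^{(M)}(w)-\psi^{(M)}(0)|\le n\tan\ell$, and the left-hand side does
not change if a constant is subtracted from $\bar\psi$.

Apply this construction to compact sets $K_m$ whose interiors increase to $W$,
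with $\tau_m\to0$. We obtain $\psi_m\in\mathcal K$ with $\psi_m(0)=0$, and
constants $\kappa_m$, such that
\begin{equation}\label{eq:approx}
 \sup_{K_m}\Bigl|\frac{\E\,\psi_m\circ F_{\tau_m}-\psi_m}{\tau_m^2}
 +B_0+B_n-\kappa_m\Bigr|\le\tau_m^2\,n\tan\ell.
\end{equation}
By the Arzel\`a--Ascoli theorem, a subsequence of $\psi_m$ converges locally
uniformly to some $\psi\in\mathcal K$.

Fix $\chi\in C_c^\infty(W)$. For each choice of signs, $F_\tau$ is jointly
smooth in $(\tau,w)$, and $F_0$ is the identity. For small $|\tau|$ it is thus
a diffeomorphism near the support of $\chi$. Changing variables gives
\[
 \int\chi\;\E f\circ F_\tau\,\dd w=\int\chi_\tau f\,\dd w
\]
for every continuous $f$, where $\chi_\tau(w)$ is smooth in $(\tau,w)$ and is
supported in a fixed compact subset of $W$. For smooth $f$, Taylor's formula
and \eqref{eq:random-map} give $\E f\circ F_\tau=f+\tau^2Lf+O(|\tau|^3)$ on the
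support of $\chi$. This identifies the Taylor coefficients of $\chi_\tau$:
\[
 \chi_\tau=\chi+\tau^2L^*\chi+O(|\tau|^3)\qquad\text{uniformly},
\]
where $L^*$ is the formal adjoint of $L$. Integrating the expression in
\eqref{eq:approx} against $\chi$, we obtain along the subsequence
\[
 \kappa_m\int\chi\,\dd w\longrightarrow
 \int\bigl(\psi L^*\chi+(B_0+B_n)\chi\bigr)\,\dd w.
\]
Taking one $\chi$ with nonzero integral shows that $\kappa_m$ converges to a
limit $\kappa$. Hence \eqref{eq:poisson} holds in the sense of distributions.
The operator $L$ is elliptic with smooth coefficients on $W$, so $\psi$ is
smooth there by interior regularity.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:mono}}

\begin{proof}
By uniform approximation, we may assume that $h$ is $C^1$ and increasing on
$[0,\pi]^{n+1}$. Set $Z_h(\ell):=\int_{\Omega_\ell}h\rho\,\dd y$. We must show
that $Z_h/Z_1$ is increasing in $\ell$. By \eqref{eq:force},
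\[
 \sum_{k=0}^ng_kB_k=\beta\sum_{i<j}(y_j-y_i)\cot(y_j-y_i)
 +\sum_{k=0}^n(a_k-c_kg_k)
\]
is bounded on $\Omega_\ell$, locally uniformly in $\ell$. We may therefore
substitute $y=\ell\hat y$ and differentiate under the integral sign, which
gives
\begin{equation}\label{eq:dilation}
 Z_h'(\ell)=\frac1\ell\int_{\Omega_\ell}
 \Bigl(nh\rho+\sum_{k=0}^ng_k\partial_{g_k}(h\rho)\Bigr)\,\dd y.
\end{equation}

Fix $\ell$ and take $\psi,\kappa$ from Lemma~\ref{lem:poisson}. Define the
velocities
\[
 X_0:=-1,\qquad X_i:=(\partial_i\psi)(w)\quad(1\le i\le n),\qquad X_{n+1}:=1.
\]
Lemma~\ref{lem:class}(i) gives $X_0\le X_1\le\cdots\le X_{n+1}$. Since
$\dd w_i/\dd y_i=1+w_i^2$, equations \eqref{eq:parts} and \eqref{eq:poisson}
show that
\begin{equation}\label{eq:continuity}
 \sum_{i=1}^n\frac{\partial X_i}{\partial y_i}
 +\sum_{k=0}^n(X_{k+1}-X_k)B_k=\kappa.
\end{equation}
Put $Y_i:=X_i-y_i/\ell$. Then $Y_0=Y_{n+1}=0$, and hence
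$\sum_{i=1}^nY_i\partial_{y_i}=\sum_{k=0}^n(Y_{k+1}-Y_k)\partial_{g_k}$. For
the vector field $Y=(Y_1,\ldots,Y_n)$, equation \eqref{eq:continuity} yields
\begin{equation}\label{eq:divergence}
 \operatorname{div}_y(h\rho Y)=\kappa h\rho
 +\rho\sum_{k=0}^n(X_{k+1}-X_k)\partial_{g_k}h
 -\frac1\ell\Bigl(nh\rho+\sum_{k=0}^ng_k\partial_{g_k}(h\rho)\Bigr).
\end{equation}
The right-hand side is bounded. The field $h\rho Y$ is $C^1$ in $\Omega_\ell$
and is $O((\min_kg_k)^\beta)$. Applying the divergence theorem on
$\{\min_kg_k>\delta\}$ and letting $\delta\downarrow0$ shows that
\eqref{eq:divergence} has integral zero. Together with \eqref{eq:dilation},
this gives
\[
 Z_h'(\ell)=\kappa Z_h(\ell)
 +\int_{\Omega_\ell}\rho\sum_{k=0}^n(X_{k+1}-X_k)\partial_{g_k}h\,\dd y.
\]
The choice $h=1$ gives $\kappa=Z_1'/Z_1$. Consequently,
\[
 \Bigl(\frac{Z_h}{Z_1}\Bigr)'(\ell)=\frac1{Z_1(\ell)}\int_{\Omega_\ell}
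 \rho\sum_{k=0}^n(X_{k+1}-X_k)\partial_{g_k}h\,\dd y\ge0.\qedhere
\]
\end{proof}

\section{Negative Association in Finite Ensembles}\label{sec:NA}

We first give a criterion which reduces negative association to inequalities
involving a single coordinate. From now on, gaps are again indexed by
$1,\ldots,N$.

\begin{Lemma}\label{lem:FM}
Let $\mathcal P$ be a family of probability measures on $\Sigma_N$ with the
following two properties, for every $\mu\in\mathcal P$ and every index $e$.
\begin{enumerate}
\item[(a)] $\Cov_\mu(g_e,h)\le0$ for every continuous increasing function $h$
of $(g_k)_{k\ne e}$.
\item[(b)] If $\E_\mu g_e>0$, then for all $t>0$ and all integers $m\ge0$, the
probability measure proportional to $g_e^me^{-tg_e}\mu$ belongs to
$\mathcal P$.
\end{enumerate}
Then every measure in $\mathcal P$ is negatively associated.
\end{Lemma}

\begin{proof}
Both properties pass to the weak closure, so we may assume that $\mathcal P$ is
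compact and nonempty. Let $f$ and $h$ be continuous increasing functions of
disjoint sets of coordinates. For $\varepsilon>0$, let $\mu\in\mathcal P$
maximize the continuous functional
\[
 \Phi(\nu):=\Cov_\nu(f,h)-\varepsilon\sum_{j=1}^N\Var_\nu(g_j).
\]
We show that $\mu$ is a point mass.

Let $e$ be any index with $\Var_\mu(g_e)>0$, so that $\E_\mu g_e>0$. For $t>0$,
set
\[
 p_m:=\E_\mu\frac{(tg_e)^me^{-tg_e}}{m!},\qquad
 \mu_m:=\frac{(tg_e)^me^{-tg_e}}{m!\,p_m}\,\mu\in\mathcal P.
\]
Then $\mu=\sum_{m\ge0}p_m\mu_m$. For continuous functions $\phi,\chi$ on
$\Sigma_N$, the law of total covariance reads
\begin{align*}
 \Cov_\mu(\phi,\chi)&=\sum_{m\ge0}p_m\Cov_{\mu_m}(\phi,\chi)+R_t(\phi,\chi),\\
 R_t(\phi,\chi)&:=\sum_{m\ge0}p_m(\E_{\mu_m}\phi-\E_\mu\phi)
 (\E_{\mu_m}\chi-\E_\mu\chi).
\end{align*}
As $t\downarrow0$, the term $m=0$ and the sum over $m\ge2$ contribute $O(t^2)$
to $R_t$. Moreover, $p_1=t\E_\mu g_e+O(t^2)$ and
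$\E_{\mu_1}\phi-\E_\mu\phi=\Cov_\mu(\phi,g_e)/\E_\mu g_e+O(t)$. Thus
\begin{equation}\label{eq:Rt}
 R_t(\phi,\chi)=t\,\frac{\Cov_\mu(\phi,g_e)\Cov_\mu(\chi,g_e)}{\E_\mu g_e}
 +O(t^2).
\end{equation}
Since $\Phi(\mu_m)\le\Phi(\mu)$ for every $m$, we have
\[
 R_t(f,h)\ge\varepsilon\sum_jR_t(g_j,g_j)\ge\varepsilon R_t(g_e,g_e).
\]
Dividing by $t$ and using \eqref{eq:Rt}, we obtain
\[
 \Cov_\mu(f,g_e)\Cov_\mu(h,g_e)\ge\varepsilon\Var_\mu(g_e)^2>0.
\]
At least one of $f,h$ does not involve $g_e$. By (a), one of the two factors is
nonpositive, and therefore both are negative.

We have shown that $\Cov_\mu(f,g_e)<0$ whenever $\Var_\mu(g_e)>0$. For the
remaining indices this covariance is zero. But
$\sum_e\Cov_\mu(f,g_e)=\Cov_\mu(f,\pi)=0$, so all the variances vanish. Hence
$\Phi(\mu)=0$, and $\Cov_\nu(f,h)\le\varepsilon N\pi^2$ for every
$\nu\in\mathcal P$. Letting $\varepsilon\downarrow0$ completes the proof.
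\end{proof}

We also need to realize conditioning as a limit of Gamma weights. Let $I$ be a
proper subset of the indices, and let $x_i>0$, $i\in I$, have sum less than
$\pi$. Multiply the density \eqref{eq:model} by
\begin{equation}\label{eq:pin}
 \prod_{i\in I}\bigl(g_ie^{-g_i/x_i}\bigr)^T,\qquad T>0.
\end{equation}
The new measure is again of the form $\mu_{q,a,c}$, with different $a$ and $c$.
The weight \eqref{eq:pin} has its unique maximum at $g_I=x$, which lies in the
support of $g_I$. Hence $g_I\to x$ in probability as $T\to\infty$. The
conditional law given $g_I$ is unaffected by the weight and is weakly
continuous at $x$. Therefore the new measure converges weakly to the original
one conditioned on $g_I=x$.

\begin{Proposition}\label{prop:charges}
Every measure $\mu_{q,a,c}$ is negatively associated, and so is its conditional
law given $g_I=x$, for $I$ and $x$ as above.
\end{Proposition}

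\begin{proof}
Fix $\beta$, and let $\mathcal P$ consist of all the measures $\mu_{a,c}$.
Property (b) of Lemma~\ref{lem:FM} is immediate. By
Proposition~\ref{prop:mono} and Chebyshev's association inequality,
\[
 \Cov(g_e,h)=\Cov\bigl(g_e,\E[h\mid g_e]\bigr)\le0,
\]
which is (a). This proves negative association for equal charges.

Next let $q_i=m_i\sqrt\beta$, with positive integers $m_i$. Take $\sum_im_i$
particles of charge $\sqrt\beta$, divided into consecutive blocks of sizes
$m_1,\ldots,m_N$. Give each gap inside a block the weight $e^{-Tg}$, and give
the $N$ gaps between blocks the weights in \eqref{eq:model}. Write the internal
gaps as $\hat g/T$, and multiply the unnormalized density by
$T^{\beta\sum_im_i(m_i-1)/2}$. As $T\to\infty$, the result converges pointwise
to the product of \eqref{eq:model} and a positive integrable function of
$\hat g$. Using $\sin z\le z$ within blocks and $\sin z\le1$ between blocks, we
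can dominate it by a fixed power of $1+\sum\hat g$ times a constant multiple of
$e^{-\sum\hat g}$. Hence the gaps between blocks converge in law to
$\mu_{q,a,c}$, which is therefore negatively associated.

As $\beta$ and the $m_i$ vary, these charge vectors are dense in
$(0,\infty)^N$, and $\mu_{q,a,c}$ depends continuously on $q$. This proves the
first assertion. The second follows from the limit $T\to\infty$ in
\eqref{eq:pin}.
\end{proof}

For strict inequalities we use Hoeffding's identity for square-integrable
variables,
\[
 \Cov(X,Y)=\iint\bigl[\Prob(X>x,Y>y)-\Prob(X>x)\Prob(Y>y)\bigr]\,\dd x\,\dd y.
\]
If $(X,Y)$ is negatively associated, the integrand is nonpositive and right
continuous. Thus $\Cov(X,Y)<0$ as soon as
\begin{equation}\label{eq:strict}
 \Prob(X>t,Y>t)<\Prob(X>t)\Prob(Y>t)\qquad\text{for some }t.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:circle}}

\begin{proof}
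Recall that $G/2$ has law $\mu_{0,0}$. Part (ii) is a case of
Proposition~\ref{prop:charges}. Part (iii) follows from \eqref{eq:strict} with
$t=\pi$, since each spacing exceeds $\pi$ with positive probability but no two
can do so together.

For (i), it suffices to compare two admissible values $x\le x'$ of $g_I$ that
differ in one coordinate $e$. Apply the weight \eqref{eq:pin} to the indices in
$I\setminus\{e\}$, and denote the resulting expectation by $\E_T$.
Proposition~\ref{prop:mono} gives
\[
 \E_T[h\mid g_e=x_e]\ge\E_T[h\mid g_e=x'_e].
\]
The argument following \eqref{eq:pin} also applies to these two conditional
laws. As $T\to\infty$, the two sides therefore converge to $\E[h\mid g_I=x]$
and $\E[h\mid g_I=x']$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:line}}

\begin{proof}
In each case we take $N$ particles of charge $\sqrt\beta$ at positions
$y_1<\cdots<y_N$, add one or two further particles, and apply
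Proposition~\ref{prop:charges}. Unless stated otherwise, the gaps carry no
weights. By continuity in the exponents, we may assume $\alpha,\gamma>0$.

For (i), add a particle of charge $T/\sqrt\beta$, and choose the origin so that
it sits at $\pm\pi/2$. The density of $y$ is proportional to
\[
 \prod_{i<j}\sin^\beta(y_j-y_i)\prod_i\cos^Ty_i.
\]
Set $\lambda_i=\sqrt T\,y_i$.

For (ii), add a particle of charge $\alpha/\sqrt\beta$ at $y_0=0$. Give the gap
$y_{k+1}-y_k$ the weight $e^{-T(N-k)(y_{k+1}-y_k)}$ for $0\le k<N$. The density
of $y$ is proportional to
\[
 \prod_{i<j}\sin^\beta(y_j-y_i)\prod_ie^{-Ty_i}\sin^\alpha y_i.
\]
Set $\lambda_i=Ty_i$.

For (iii), add particles of charges $\alpha/\sqrt\beta$ and $\gamma/\sqrt\beta$
at $y_0=0$ and $y_{N+1}$, and condition the gap that closes the circle to equal
$\pi-1/T$. Then $y_{N+1}=1/T$, and the density of $y$ is proportional to
\[
 \prod_{1\le i<j\le N}\sin^\beta(y_j-y_i)
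 \prod_{i=1}^N\sin^\alpha y_i\,\sin^\gamma(1/T-y_i).
\]
Set $\lambda_i=Ty_i$.

In all three cases, the law of $\lambda$ converges to \eqref{eq:line} with the
stated weight as $T\to\infty$. This follows by dominated convergence from
$\sin z\le z$ for $z\ge0$ and $\cos z\le e^{-z^2/2}$ for $|z|\le\pi/2$. The
vectors in the theorem are thus weak limits of rescaled subfamilies of
negatively associated gaps.
\end{proof}

\section{Bulk and Edge Limits}\label{sec:limits}

Throughout this section, $\Xi$ denotes the $\Sine_\beta$ process with unit
intensity. Probabilities involving the $s_k$ refer to its Palm measure.

\subsection{Proof of negative association in Theorem~\ref{thm:limits}}

\begin{proof}
For each fixed $k$, the $k$ largest points of the Gaussian ensemble, centered
and rescaled, converge jointly in law to $(\zeta_1,\ldots,\zeta_k)$
\cite[Theorem~1.1]{RRV11}. Theorem~\ref{thm:line}(i) therefore implies that
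$(\Delta_k)$ is negatively associated.

In the bulk, let $\Xi_N$ be the $N$-periodic extension of the points
$N\theta_j/(2\pi)$. This process is stationary with unit intensity, and its
Palm spacings are the periodic extension of $NG/(2\pi)$. By \cite{KS09,VV17},
$\Xi_N$ converges in law to $\Xi$, which is simple and has infinitely many
points in both directions.

Let $f$ be a bounded continuous function of finitely many spacings. For either
process, the Palm expectation of $f$ is the expectation of
\[
 \sum_{x\in[0,1]}f(\text{spacings seen from }x),
\]
where $x$ runs over the points of the process. This functional is almost surely
continuous at $\Xi$, and it is bounded by $\|f\|_\infty$ times the number of
points in $[0,1]$. The variables $\Xi_N[0,1]$ converge in law to $\Xi[0,1]$,
and all have mean one, so they are uniformly integrable. Hence the Palm
spacings converge in finite-dimensional distributions, and
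Theorem~\ref{thm:circle}(ii) applies in the limit.
\end{proof}

\subsection{Proof of \eqref{eq:sine-strict}}

\begin{proof}
Set $\omega:=\pi^2\beta/16$. Valk\'o and Vir\'ag \cite[Theorem~5]{VV09} proved
that, for each fixed $k\ge0$,
\begin{equation}\label{eq:VV}
 \Prob(\Xi(0,t]\le k)=\exp\bigl[-(\omega+o(1))t^2\bigr],\qquad t\to\infty;
\end{equation}
see also \cite{HV15}. The Palm inversion formula gives
\begin{equation}\label{eq:palm}
 \Prob(\Xi(0,t]\le k)=\E\int_0^{s_0}
 \mathbf1_{\{r+s_1+\cdots+s_k>t\}}\,\dd r.
\end{equation}
For $k=0$, the right-hand side is $\int_t^\infty\Prob(s_0>r)\,\dd r$. In
particular, $s_0$ has finite variance, and
\[
 t\,\Prob(s_0>t)\ge\Prob(\Xi(0,t]=0)-\Prob(\Xi(0,2t]=0)
 =e^{-(\omega+o(1))t^2}.
\]
For $k\ge1$ and $t\ge1$, apply \eqref{eq:palm} to the interval $(0,2t-1]$. On
the event $\{s_0>t,\ s_k>t\}$, every $r\in(t-1,t)$ contributes to the integral.
Thus
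\[
 \Prob(s_0>t,\ s_k>t)\le\Prob(\Xi(0,2t-1]\le k)=e^{-(4\omega+o(1))t^2},
\]
whereas $\Prob(s_0>t)\Prob(s_k>t)\ge e^{-(2\omega+o(1))t^2}$. Hence
\eqref{eq:strict} holds for large $t$.
\end{proof}

\subsection{Proof of \eqref{eq:airy-strict}}

\begin{proof}
Let $\beta=2$ and $i<j$. By Liu \cite[Theorem~1.1]{Liu26}, for each fixed $k$,
\begin{equation}\label{eq:Liu}
 \log\Prob(\Delta_k>t)=-\frac{4k}3t^{3/2}+O(t^{3/4}),\qquad t\to\infty.
\end{equation}
In particular, the gaps have finite variance. Choose $0<\delta<1$ so small that
\[
 \sigma:=i(2-\delta)^{3/2}+(j-i)(1-\delta)^{3/2}>i+j,
\]
which is possible because $2^{3/2}>2$. If $\Delta_i>t$ and $\Delta_j>t$, then
either $\zeta_{j+1}<-\delta t$, or both $\zeta_i>(2-\delta)t$ and
$\zeta_j>(1-\delta)t$.

Let $M(x)$ be the number of points above $x$. The process is determinantal with
the Airy kernel, and $\log\E M(x)\sim-\frac43x^{3/2}$ as $x\to+\infty$.
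Hadamard's inequality for the $j$-point correlation function bounds the
probability of the second alternative by
\[
 \bigl[\E M((2-\delta)t)\bigr]^i\bigl[\E M((1-\delta)t)\bigr]^{j-i}
 =\exp\Bigl[-\Bigl(\frac43\sigma+o(1)\Bigr)t^{3/2}\Bigr].
\]
For the first alternative, $M(-x)$ is distributed as a sum of independent
Bernoulli variables \cite[Theorem~7]{HKPV06}. As $x\to\infty$, its mean is
asymptotic to $2x^{3/2}/(3\pi)$ and its variance is $O(\log x)$ \cite{Sosh00}.
Bennett's inequality therefore gives, for some $c>0$ and all large $t$,
\[
 \Prob(\zeta_{j+1}<-\delta t)\le\Prob(M(-\delta t)\le j)
 \le\exp(-ct^{3/2}\log t).
\]
By \eqref{eq:Liu} and $\sigma>i+j$, both probabilities are negligible compared
with $\Prob(\Delta_i>t)\Prob(\Delta_j>t)$. Thus \eqref{eq:strict} holds for
large $t$.
\end{proof}

\end{document}
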